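\documentclass[a4paper]{amsart}

\usepackage[mathcal]{euscript}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\def\lto{\longrightarrow}
\def\AA{\mathbb{A}}
\def\NN{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\str{\mathcal{O}}
\def\eps{\varepsilon}
\def\red{\mathrm{red}}

\def\sfD{\mathsf{D}}
\def\sfL{\mathsf{L}}
\def\sfP{\mathsf{P}}
\def\sfS{\mathsf{S}}
\def\sfT{\mathsf{T}}

\def\mcI{\mathcal{I}}
\def\mcN{\mathcal{N}}
\def\mcV{\mathcal{V}}

\def\mfa{\mathfrak{a}}
\def\mfc{\mathfrak{c}}
\def\mfm{\mathfrak{m}}
\def\mfn{\mathfrak{n}}

\DeclareMathOperator{\End}{End}
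\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\sExt}{\mathcal{E}\mathit{xt}}
\DeclareMathOperator{\Modu}{Mod}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Thick}{Thick}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\hocolim}{hocolim}

\title{Localizations that points do not classify}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the frame of smashing subcategories of the derived category of a commutative ring need not be spatial: it can be arbitrarily large and have a single point. For noetherian schemes we prove a dichotomy. If every non-zero coherent sheaf has a non-zero global section, then the localizing subcategories of the derived category correspond to the subsets of the scheme. Otherwise they form a proper class.
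\end{abstract}

\maketitle

\section{Introduction}

The usual way to classify localizations of a triangulated category is to find a space and to match them with subsets of it. The model is Neeman's theorem \cite{NeeChro}. For a commutative noetherian ring $R$, the localizing subcategories of the derived category $\sfD(R)$ correspond to the subsets of $\Spec R$, and the smashing ones to the specialization closed subsets. This article answers two questions about the reach of that picture. Can the smashing subcategories always be described by some space, if we are free to choose it? And for which noetherian schemes can all localizing subcategories be described by one?

We first review the background. The smashing ideals of a rigidly-compactly generated tensor triangulated category form a frame, by a theorem of Balmer, Krause, and Stevenson \cite{BKS}. So they obey the same distributive law as the open subsets of a space. If this frame is spatial then they really are the open subsets of a space, the smashing spectrum, whose theory is developed by Balchin and Stevenson \cite{BS}. Spatiality holds whenever the smashing conjecture does, and the hope has been that it survives the failure of that conjecture \cite{Keller}. Whether it always does is a basic problem of the subject; see \cite{GMSVZ} for a recent approach through purity. Aoki \cite{Aoki} has given non-spatial examples among categories of sheaves, but these lie outside the rigidly-compactly generated setting.

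On a noetherian scheme the localizing tensor ideals correspond to subsets \cite{AJS}, but a localizing subcategory need not be an ideal. Krause and Stevenson \cite{KS} raised the problem of classifying all of them. They determined the cohomological localizing subcategories for the projective line, asked whether there are others, and pointed out that one rarely knows whether the localizing subcategories form a set.

Our first result settles the spatiality problem in the negative, already for derived categories of commutative rings. The failure is as severe as it could be: \emph{there are commutative rings with arbitrarily many smashing subcategories whose smashing spectrum is a single point} (Corollary~\ref{cor:onepoint}). Such rings are not isolated accidents. We show in Theorem~\ref{thm:smashing} that every commutative ring $A$ has a nil thickening which retains all smashing subcategories of $\sfD(A)$, while its smashing spectrum is only that of $A_\red$. The reason is that a nilpotent element can be made to vanish on each member of a finite cover by smashing localizations without being made zero. There is also a countable integral domain whose frame is not spatial (Example~\ref{ex:domain}).

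Our second result, Theorem~\ref{thm:dichotomy}, locates the exact boundary of Neeman's classification among all noetherian schemes. \emph{If every non-zero coherent sheaf on $X$ has a non-zero global section, then the localizing subcategories of $\sfD(\QCoh X)$ correspond to the subsets of $X$. In every other case they do not form a set, and not all of them are cohomological.} No separatedness, excellence, or finite dimensionality is assumed. The boundary is not one of the familiar ones: the first case includes schemes that are not quasi-affine, and the second includes varieties that contain no complete curve.

The two proofs are independent. The first starts from the flat idempotent ideals in Keller's counterexample \cite{Keller}, which goes back to Wodzicki. The second uses the large rigid families of Shelah and Corner \cite{Shelah,Corner}. We turn these into sheaves by means of subsheaves of the function field, as one does for torsion-free abelian groups \cite{Butler}; Ringel's work on the Kronecker algebra \cite{Ringel} is a close relative.

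\section{Preliminaries}

Here we set up notation and state the results from the literature on which we rely. All rings are commutative and all sheaves are quasi-coherent. Tensor products and pushforwards of objects of derived categories are derived.

\subsection{Localizing subcategories and supports}

Let $\sfT$ be a compactly generated triangulated category. A \emph{localizing} subcategory is a triangulated subcategory closed under coproducts. We write $\Loc(M)$ and $\Thick(M)$ for the localizing and the thick subcategory generated by $M$, and $\sfL^\perp$ for the full subcategory of objects receiving no non-zero map from $\sfL$.

Following \cite{KS}, a localizing subcategory is \emph{cohomological} if it has the form $\{M\mid H(\Sigma^nM)=0\text{ for all }n\}$ for a coproduct preserving cohomological functor $H$ from $\sfT$ to an (AB5) abelian category.

\begin{lem}\label{lem:cohomset}
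The cohomological localizing subcategories of $\sfT$ form a set.
\end{lem}
\begin{proof}
Each of them is the preimage, under the restricted Yoneda functor, of a localizing subcategory of the Grothendieck category $\Modu\sfT^c$; see the proof of \cite[Proposition~3.2.7]{KS}. The latter subcategory is determined by the quotients of a fixed generator which it contains.
\end{proof}

Let $X$ be a noetherian scheme and put $\sfD(X)=\sfD(\QCoh X)$. This category is compactly generated by the perfect complexes. For $x\in X$ we regard the residue field $k(x)$ as a sheaf on $X$. For an object $M$ and a subset $\mcV\subseteq X$ we set
\[
\supp M=\{x\in X\mid k(x)\otimes M\neq0\},\qquad
\Gamma_\mcV\sfD(X)=\{M\mid \supp M\subseteq\mcV\}.
\]
We have $\supp(M\otimes N)=\supp M\cap\supp N$.

\begin{thm}[\cite{NeeChro,AJS}]\label{thm:ideals}
The assignment $\mcV\mapsto\Gamma_\mcV\sfD(X)$ is a bijection from the subsets of $X$ to the localizing tensor ideals of $\sfD(X)$. In particular, an object with empty support is zero.
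\end{thm}

We also need a standard piece of d\'evissage.

\begin{lem}\label{lem:devissage}
Let $x$ be an associated point of a sheaf $G$, and let $Z$ be its closure with the reduced structure. Then $G$ has a subsheaf isomorphic to a non-zero ideal of $\str_Z$.
\end{lem}
\begin{proof}
Choose a coherent subsheaf $G'\subseteq G$ which is an $\str_Z$-module and has stalk $k(x)$ at $x$. There is an isomorphism $\str_Z\to G'$ over a dense open subset of $Z$. It extends to a morphism $\mcI\to G'$ for some non-zero ideal $\mcI\subseteq\str_Z$, and this morphism is injective because it is so at $x$.
\end{proof}

\subsection{The frame of smashing subcategories}\label{sec:frame}

Let $R$ be a ring. Every localizing subcategory of $\sfD(R)$ is a tensor ideal. A localizing subcategory is \emph{smashing} if its inclusion has a coproduct preserving right adjoint. By \cite{BF} the smashing subcategories correspond to the isomorphism classes of triangles
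\[
e\lto R\lto f\lto\Sigma e\qquad\text{with}\qquad e\otimes f=0.
\]
The subcategory belonging to such a triangle is
\[
\sfS=\Loc(e)=\{M\mid f\otimes M=0\},
\]
and $f$ lies in $\sfS^\perp$. If $\sfS'$ is given by $e'$ and $f'$, then $\sfS\subseteq\sfS'$ if and only if $e\otimes f'=0$, and $\sfS\cap\sfS'$ is given by $e\otimes e'$.

The smashing subcategories form a complete lattice $\Sm(R)$. Finite meets are intersections, and the join of a family is the localizing subcategory it generates. By \cite{BKS} this lattice is a \emph{frame}, that is, finite meets distribute over arbitrary joins.

\begin{defn}
A smashing subcategory $\sfP\neq\sfD(R)$ is \emph{prime} if $\sfS\cap\sfS'\subseteq\sfP$ implies $\sfS\subseteq\sfP$ or $\sfS'\subseteq\sfP$, for all $\sfS,\sfS'\in\Sm(R)$. The \emph{smashing spectrum} is the set of primes, with open subsets $\{\sfP\mid\sfS\not\subseteq\sfP\}$ for $\sfS\in\Sm(R)$. The frame $\Sm(R)$ is \emph{spatial} if distinct smashing subcategories give distinct open subsets.
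\end{defn}

\begin{rem}\label{rem:universal}
No other space can do better. Let $\sigma$ be a map from $\Sm(R)$ to the subsets of some set which takes joins to unions and finite meets to intersections. For an element $x$ of that set, the join $\sfP_x$ of all $\sfS$ with $x\notin\sigma(\sfS)$ is prime, and $x\in\sigma(\sfS)$ if and only if $\sfS\not\subseteq\sfP_x$. Thus $\sigma$ can only be injective if $\Sm(R)$ is spatial.
\end{rem}

\subsection{Vector spaces with distinguished subspaces}\label{sec:systems}

Let $K$ be a field. A \emph{system} is a $K$-vector space with an indexed family of subspaces. A morphism of systems with the same index set is a linear map respecting the subspaces. The following is a special case of the existence of fully rigid systems of modules, which rests on a construction of Shelah \cite{Shelah}.

\begin{thm}[\cite{Corner}, see also \cite{GM}]\label{thm:corner}
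For every cardinal $\lambda$ there is a family of $\lambda$ infinite dimensional systems with five subspaces such that each has endomorphism ring $K$, and there is no non-zero morphism between distinct members.
\end{thm}

We will use these systems in an enlarged form. Let $U$ be one of them. Put $W=U^\NN$, with projections $\pi_n\colon W\to U$, and $V=U\oplus W$. We equip $V$ with the countable family $(V_i)_{i\in I}$ consisting of the five subspaces of $U$, the summands $U$ and $W$, and the graphs
\[
H_n=\{\pi_n(w)+w\mid w\in W\}\qquad(n\in\NN).
\]
Observe that
\begin{equation}\label{eq:intersections}
U\cap H_n=0\quad\text{for all }n,\qquad\text{and}\qquad W\cap\bigcap_{n}H_n=0.
\end{equation}
Observe also that some vector of $V$ lies in none of the $V_i$: take $u+(u',u',\ldots)$ with $u,u'\in U$ linearly independent.

\begin{lem}\label{lem:systems}
Let $V$ and $V'$ be obtained in this way from members $U$ and $U'$ of a family as in Theorem~\ref{thm:corner}. Let $F/K$ be a field extension, and let $\phi\colon V\to V'\otimes_KF$ be a $K$-linear map with $\phi(V_i)\subseteq V'_i\otimes_KF$ for all $i\in I$. If $U\neq U'$ then $\phi=0$. If $U=U'$ then there is $c\in F$ with $\phi(v)=v\otimes c$ for all $v$.
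\end{lem}
\begin{proof}
Taking components with respect to a basis of $F$, we may assume $F=K$. Then $\phi$ restricts to a morphism $U\to U'$. After subtracting a scalar in the case $U=U'$, we have $\phi(U)=0$. For $w\in W$ it follows that $\phi(w)=\phi(\pi_n(w)+w)$ lies in $W'\cap H'_n$ for every $n$. So $\phi(w)=0$.
\end{proof}

\section{Smashing localizations for commutative rings}

The aim of this section is to construct non-zero smashing subcategories that are contained in every prime. We first describe a configuration of elements which forces this, and then show that any ring can be enlarged so as to contain many such configurations.

\subsection{Localizations from systems of roots}

Throughout this section $\eps$ ranges over the positive elements of $\ZZ[1/2]$. We write $\ZZ[z^\eps]$ for the ring obtained from $\ZZ[z]$ by adjoining compatible $2^r$th roots of $z$ for all $r$, and similarly for several variables.

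\begin{defn}
A \emph{system of roots} $z$ in a ring $R$ is a ring homomorphism $\ZZ[z^\eps]\to R$. We denote the image of $z^\eps$ by the same symbol, and call $z$ a system of roots \emph{of} the element $z^1$. The product of two systems is given by $(zw)^\eps=z^\eps w^\eps$.
\end{defn}

The ideal $J$ of $\ZZ[z^\eps]$ generated by all $z^\eps$ is the union of the principal ideals $(z^{1/2^r})$. So it is flat, and $J\otimes J\cong J^2=J$. Derived base change of $J\to\ZZ[z^\eps]$ along a system of roots in $R$ therefore gives a morphism $e(z)\to R$ which defines a smashing subcategory
\[
\sfS(z)=\Loc(e(z))\subseteq\sfD(R).
\]
No flatness of $R$ is needed for this. Explicitly,
\begin{equation}\label{eq:telescope}
e(z)\cong\hocolim\bigl(R\xrightarrow{z^{1/2}}R\xrightarrow{z^{1/4}}R\xrightarrow{z^{1/8}}\cdots\bigr).
\end{equation}

\begin{lem}\label{lem:roots}
Let $z$ and $w$ be systems of roots in $R$.
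\begin{enumerate}
\item We have $\sfS(z)\cap\sfS(w)=\sfS(zw)$.
\item An $R$-module $M$ satisfies $e(z)\otimes M=0$ if and only if $z^\eps M=0$ for all $\eps$.
\item The element $z^1$ annihilates the cohomology of every object of $\sfS(z)^\perp$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) It suffices to prove $e(z)\otimes e(w)\cong e(zw)$ over $\ZZ[z^\eps,w^\eps]$. There all three objects are flat ideals, and the third is the product of the first two.

(2) If all $z^\eps$ annihilate $M$ then $e(z)\otimes M=0$ by \eqref{eq:telescope}. For the converse note that the image of $H^0(e(z)\otimes M)\to M$ is $\sum_\eps z^\eps M$.

(3) The map $z^1\colon R\to R$ factors through $e(z)$. So it induces zero on $\Hom(R,\Sigma^nM)$ for $M\in\sfS(z)^\perp$.
\end{proof}

\begin{defn}
An element $a\in R$ is \emph{negligible} if there are systems of roots $z_1,\ldots,z_m$ of $a$ in $R$ such that $z_1^\eps\cdots z_m^\eps=0$ for all $\eps$.
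\end{defn}

The point of this definition is that no prime can distinguish a negligible element from zero.

\begin{lem}\label{lem:negligible}
Let $a\in R$ be negligible and let $\sfP$ be a prime smashing subcategory. Then $a$ annihilates the cohomology of every object of $\sfP^\perp$.
\end{lem}
\begin{proof}
By parts (1) and (2) of Lemma~\ref{lem:roots} we have $\sfS(z_1)\cap\cdots\cap\sfS(z_m)=0$. As $\sfP$ is prime it contains some $\sfS(z_j)$. Then $\sfP^\perp\subseteq\sfS(z_j)^\perp$ and part (3) applies.
\end{proof}

\begin{prop}\label{prop:invisible}
Let $\mfn$ be a flat ideal of $R$ with $\mfn^2=\mfn$, all of whose elements are negligible. Then $\Loc(\mfn)$ is smashing, and it is contained in every prime smashing subcategory.
\end{prop}
\begin{proof}
We have $\mfn\otimes R/\mfn=0$, so $\Loc(\mfn)$ is smashing. Let $\sfP$ be prime, with triangle $e\to R\to f\to\Sigma e$. By Lemma~\ref{lem:negligible} each $H^i(f)$ is an $R/\mfn$-module. Hence
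\[
H^i(\mfn\otimes f)\cong\mfn\otimes_RH^i(f)\cong\mfn/\mfn^2\otimes_RH^i(f)=0,
\]
and this says that $\mfn$ lies in $\sfP$.
\end{proof}

\subsection{Two ways of thickening a ring}

A negligible element is nilpotent. We now show that this is the only restriction, and that flatness can be arranged at the same time.

\begin{defn}
A ring extension $A\subseteq B$ is a \emph{split thickening} if $A$ is a direct summand of $B$ as an $A$-module, and $B$ is generated as an $A$-algebra by nilpotent elements.
\end{defn}

For a split thickening the map $A_\red\to B_\red$ is an isomorphism. Split thickenings are closed under composition, under tensor products of arbitrary families over $A$, and under unions of sequences $A\subseteq A_1\subseteq A_2\subseteq\cdots$ of split thickenings. Indeed, in each case one composes or tensors chosen retractions, and these are compatible with the passage to the colimit because they fix $1$.

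\begin{lem}\label{lem:thick1}
Let $a\in A$ be nilpotent. There is a countably generated split thickening of $A$ in which $a$ is negligible.
\end{lem}
\begin{proof}
Suppose $a^m=0$, and consider
\[
\Lambda=\ZZ[z_1^\eps,\ldots,z_m^\eps]/(z_1^\eps\cdots z_m^\eps\mid\eps>0).
\]
This ring has a basis of monomials in which at least one exponent is zero. Reducing the exponents modulo $\ZZ$ gives a grading by $(\ZZ[1/2]/\ZZ)^m$, whose degree zero part is
\[
\Lambda_0=\ZZ[z_1,\ldots,z_m]/(z_1\cdots z_m).
\]
In particular, $\Lambda_0$ is a summand of the $\Lambda_0$-module $\Lambda$. Since $a^m=0$ there is a homomorphism $\Lambda_0\to A$ sending every $z_j$ to $a$. Put $B=A\otimes_{\Lambda_0}\Lambda$, the ordinary tensor product. Then $A$ is a summand of $B$, the generators $z_j^\eps$ are nilpotent in $B$, and they show that $a$ is negligible.
\end{proof}

\begin{lem}\label{lem:thick2}
Let $\mfa\subseteq A$ be an ideal generated by finitely many nilpotent elements. There are a finitely generated split thickening $B$ of $A$, a nilpotent element $y\in B$, and an $A$-linear map $b\colon\mfa\to B$ with nilpotent values, such that $x=b(x)y$ for all $x\in\mfa$.
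\end{lem}
\begin{proof}
Suppose $\mfa^m=0$. The extended Rees algebra $A[y,\mfa y^{-1}]\subseteq A[y,y^{-1}]$ is $\ZZ$-graded, with $A$ in degree zero and $\mfa^my^{-m}=0$ in degree $-m$. So the graded ring
\[
B=A[y,\mfa y^{-1}]/(y^m)
\]
still has $A$ as its degree zero part. It is generated by $y$ and the elements $b(x)=xy^{-1}$, all of which are nilpotent.
\end{proof}

\subsection{The smashing spectrum of a thickening}

It remains to iterate the two constructions.

\begin{thm}\label{thm:smashing}
Every commutative ring $A$ has a split thickening $R$, of cardinality at most $\max(|A|,\aleph_0)$, with the following properties.
\begin{enumerate}
\item Base change embeds $\Sm(A)$ into $\Sm(R)$.
\item The nilradical $\mfn$ of $R$ generates a smashing subcategory of $\sfD(R)$ which is contained in every prime smashing subcategory.
\item The smashing spectrum of $\sfD(R)$ is homeomorphic to that of $\sfD(A_\red)$.
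\end{enumerate}
In particular, if $A$ is not reduced then the frame $\Sm(R)$ is not spatial.
\end{thm}
\begin{proof}
Put $A_0=A$. Given $A_r$, choose a thickening as in Lemma~\ref{lem:thick1} for each nilpotent element of $A_r$, and one as in Lemma~\ref{lem:thick2} for each ideal generated by finitely many nilpotent elements. Let $A_{r+1}$ be the ordinary tensor product over $A_r$ of all of these. Then $R=\bigcup_rA_r$ is a split thickening of $A$ of the stated size.

(1) Let $\sfS,\sfS'\in\Sm(A)$ be given by triangles with terms $e,f$ and $e',f'$. If the base change of $\sfS$ is contained in that of $\sfS'$, then $e\otimes_Af'\otimes_AR=0$. As $A$ is a summand of $R$ we get $e\otimes_Af'=0$, that is, $\sfS\subseteq\sfS'$.

(2) We check the hypotheses of Proposition~\ref{prop:invisible}. An element of $\mfn$ lies in some $A_r$, so it is negligible in $A_{r+1}$ and hence in $R$. It is also a product of two nilpotent elements of $A_{r+1}$, so $\mfn^2=\mfn$. Now consider a relation $\sum_ia_ix_i=0$ with $a_i\in R$ and $x_i\in\mfn$. All these elements lie in some $A_r$. The thickening attached to the ideal of $A_r$ generated by the $x_i$ provides $y\in\mfn$ and $b(x_i)\in R$ with
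\[
x_i=b(x_i)y\qquad\text{and}\qquad\sum_ia_ib(x_i)=b\Bigl(\sum_ia_ix_i\Bigr)=0.
\]
So $\mfn$ is flat by the equational criterion.

(3) As $\mfn\otimes R/\mfn=0$, base change identifies $\sfD(R)/\Loc(\mfn)$ with $\sfD(R/\mfn)$, and $R/\mfn=A_\red$. Thus $\Sm(A_\red)$ is the interval of $\Sm(R)$ above $\Loc(\mfn)$. By distributivity, the primes of this interval are the primes of $\Sm(R)$ that lie in it. By (2) these are all the primes. The topologies agree, because $\sfS$ and $\sfS\vee\Loc(\mfn)$ define the same open subset.

Finally, if $A$ is not reduced then $\Loc(\mfn)\neq0$, although both $\Loc(\mfn)$ and $0$ define the empty open subset.
\end{proof}

\begin{cor}\label{cor:onepoint}
Let $k$ be a field and $\kappa$ an infinite cardinal. There is a commutative $k$-algebra $R$, with a single prime ideal and of cardinality $\max(|k|,\kappa)$, such that $\sfD(R)$ has at least $2^\kappa$ smashing subcategories and exactly one of them is prime.
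\end{cor}
\begin{proof}
Let $A=k[z_i^\eps\mid i\in\kappa]/(z_i\mid i\in\kappa)$. For $l\in\kappa$ let $M_l$ be the quotient of $A$ by all $z_i^\eps$ with $i\neq l$. By Lemma~\ref{lem:roots}(2) we have $e(z_i)\otimes M_l=0$ if and only if $i\neq l$. So $\sfS(z_l)$ is not contained in the join of the other $\sfS(z_i)$, and the joins of the $2^\kappa$ subfamilies of $(\sfS(z_i))_{i\in\kappa}$ are distinct.

Now apply Theorem~\ref{thm:smashing}. We have $A_\red=k$, and the smashing spectrum of $\sfD(k)$ is a point.
\end{proof}

\begin{rem}
For these rings the smashing spectrum agrees with the spectrum of the perfect complexes, as both are a point, and yet the smashing conjecture fails. By Remark~\ref{rem:universal}, any notion of support compatible with joins and finite meets assigns the empty set to every proper smashing subcategory of $\sfD(R)$.
\end{rem}

Nilpotent elements are not needed if one only wants spatiality to fail.

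\begin{ex}\label{ex:domain}
Let $k$ be a countable field. Take variables $t$ and $z_{nj}$ for $n\geq1$ and $1\leq j\leq2^n$. Inside the ring of Laurent polynomials over $k$ with exponents in $\ZZ[1/2]$, let $R$ be the subalgebra generated by the monomials
\[
t^\eps,\qquad z_{nj}^\eps,\qquad t^{1/2^n}z_{nj}^{-1}.
\]
This is a countable domain. Put $z_n=\prod_jz_{nj}$, and let $\sfS$ be the join of the $\sfS(z_n)$.

Let $\sfP\supseteq\sfS$ be prime, with triangle $e\to R\to f\to\Sigma e$. For each $n$ it contains some $\sfS(z_{nj})$. Since $z_{nj}$ divides $t^{1/2^n}$, Lemma~\ref{lem:roots}(3) shows that $t^{1/2^n}$ is zero in $H^0(f)\cong\End(f)$. So $e(t)\otimes f=0$ by \eqref{eq:telescope}, and $\sfP$ contains $\sfS(t)$.

However, $\sfS$ does not contain $\sfS(t)$. A monomial of $R$ with a negative exponent in each of $z_{n1},\ldots,z_{n2^n}$ has degree at least $1$ in $t$. Therefore $t^{1/2}$ is non-zero in the quotient $M$ of $R$ by all $z_n^\eps$. By Lemma~\ref{lem:roots}(2) we have $\sfS\otimes M=0$ and $e(t)\otimes M\neq0$. So no prime separates $\sfS$ from the strictly larger $\sfS\vee\sfS(t)$, and $\Sm(R)$ is not spatial.
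\end{ex}

\section{Arbitrary localizations for noetherian schemes}

From now on $X$ is a noetherian scheme, and we consider all localizing subcategories of $\sfD(X)$. Let us say that $X$ \emph{has enough sections} if $\Gamma(X,G)\neq0$ for every non-zero coherent sheaf $G$. This property passes to closed subschemes. We treat such schemes in the first subsection, and all others in the following three.

\subsection{Schemes with enough sections}

We will show that the structure sheaf generates $\sfD(X)$. The difficulty is to produce functions on closed subschemes which act on perfect complexes. We lift them in two steps.

\begin{lem}\label{lem:function}
Let $Z$ be a noetherian scheme with enough sections and $U\subseteq Z$ a non-empty affine open subset. There is $f\in\Gamma(Z,\str_Z)$ whose non-vanishing locus $Z_f$ is non-empty and contained in $U$. In particular $Z_f$ is affine.
\end{lem}
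\begin{proof}
If $Z$ is reduced, take a non-zero global section of the ideal of $Z\setminus U$. By induction it remains to show the following: if $\mcN$ is an ideal of square zero and $f$ is such a function on $Z'=V(\mcN)$, then a power of $f$ lifts to $Z$.

The connecting map $\delta\colon\Gamma(Z',\str_{Z'})\to H^1(Z',\mcN)$ is a derivation, and
\[
H^1(Z',\mcN)[f^{-1}]=H^1(Z'_f,\mcN)=0.
\]
Hence $\delta(f^m)=mf^{m-1}\delta(f)=0$ for large $m$.
\end{proof}

\begin{lem}\label{lem:endo}
Suppose $X$ has enough sections, and let $P$ be a non-zero perfect complex. There are an endomorphism $g$ of $P$ and a non-empty open subset $\Omega\subseteq\supp P$, contained in an affine open subset of $X$, such that $g\otimes k(x)$ is invertible for $x\in\Omega$ and zero for $x\notin\Omega$.
\end{lem}
\begin{proof}
Let $Z$ be the closed subscheme defined by the kernel of $\str_X\to\sExt^0(P,P)$. Its underlying set is $\supp P$. Choose an affine open subset $U\subseteq X$ meeting $Z$, and use Lemma~\ref{lem:function} to find $f\in\Gamma(Z,\str_Z)$ with $\varnothing\neq Z_f\subseteq U$. Consider the multiplicative spectral sequence
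\[
E_2^{p,q}=H^p(X,\sExt^q(P,P))\Longrightarrow\Ext^{p+q}(P,P).
\]
The sheaves $\sExt^q(P,P)$ are $\str_Z$-modules, and $f$ defines a central element of $E_2^{0,0}$. Since $Z_f$ is affine, every element of $E_2^{p,q}$ with $p>0$ is annihilated by a power of $f$.

Suppose a power $h$ of $f$ survives to $E_r$. Then $h$ is central in $E_r$, and $d_r(h)\in E_r^{r,1-r}$ is annihilated by a power of $h$. So $d_r(h^m)=mh^{m-1}d_r(h)=0$ for large $m$, and $h^m$ survives to $E_{r+1}$. Only finitely many rows are non-zero, so some power $f^m$ is a permanent cycle. It is represented by an endomorphism $g$ of $P$ which is locally multiplication by a lift of $f^m$. Take $\Omega=Z_f$.
\end{proof}

\begin{prop}\label{prop:generate}
If $X$ has enough sections then $\sfD(X)=\Loc(\str_X)$.
\end{prop}
\begin{proof}
As $\str_X$ is compact, we have to show that $\mathbf{R}\Gamma(X,M)=0$ implies $M=0$. Suppose instead that there is a point $x\in\supp M$. Among the objects of $\Thick(\str_X)$ whose support contains $x$, choose $P$ with minimal support. Take $g$ and $\Omega$ as in Lemma~\ref{lem:endo}, and let $j\colon U\to X$ be an affine open subset containing $\Omega$.

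The cone of $g$ lies in $\Thick(\str_X)$ and has support $\supp P\setminus\Omega$. So $x\in\Omega$ by minimality. The telescope $Q=P[g^{-1}]$ lies in $\Loc(\str_X)$ and has support $\Omega$. Thus $N=M\otimes Q$ is non-zero and supported in $U$. The cone of $N\to j_*j^*N$ has empty support, so this map is invertible by Theorem~\ref{thm:ideals}. As $U$ is affine,
\[
\mathbf{R}\Gamma(X,N)=\mathbf{R}\Gamma(U,j^*N)\neq0.
\]
But the functor $\mathbf{R}\Gamma(X,M\otimes-)$ preserves coproducts and vanishes on $\str_X$, so it vanishes on $Q$. This is a contradiction.
\end{proof}

\subsection{Rigid families of sheaves}\label{sec:bricks}

In this and the next two subsections we assume that $X$ does not have enough sections. We begin by isolating the part of $X$ that is responsible.

\begin{lem}\label{lem:Y}
There is an affine morphism $Y\to X$, locally given by a localization of a quotient ring, such that $Y$ is integral and noetherian, $\Gamma(Y,\str_Y)$ is a field, and $Y$ has infinitely many points of codimension one.
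\end{lem}
\begin{proof}
By Lemma~\ref{lem:devissage} there are an integral closed subscheme $Z$ and a non-zero ideal $\mcI\subseteq\str_Z$ with $\Gamma(Z,\mcI)=0$. Let $K$ be the field of fractions of $B=\Gamma(Z,\str_Z)$, and put $Y=Z\times_{\Spec B}\Spec K$. This scheme is integral and noetherian. By flat base change $\Gamma(Y,\str_Y)=K$ and $\Gamma(Y,\mcI|_Y)=0$. So $\mcI|_Y$ is a proper non-zero ideal and $Y$ is not a point.

Suppose $Y$ has only finitely many points $x_1,\ldots,x_r$ of codimension one. By the principal ideal theorem and prime avoidance, these are all the non-generic points of $Y$. So $r\geq1$, and $K$ is the intersection of their local rings $(O_i,\mfm_i)$ in the function field $F$. The normalization of $O_i$ is a semilocal Dedekind domain by the Krull--Akizuki theorem. By weak approximation there is a non-zero $f\in F$ lying in the Jacobson radical of each of these normalizations.

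The ring $O_i[f]$ is finite over $O_i$, so the conductor $\mfc_i$ of this extension is non-zero. Then $\mfc_i\mfm_i$ is a non-zero ideal of the one-dimensional domain $O_i[f]$, and it contains a power of $f$ because $f$ lies in the Jacobson radical. Hence some power of $f$ lies in every $\mfm_i$. It is a non-zero non-unit of the field $K$, which is absurd.
\end{proof}

Fix such a scheme $Y$. Let $\eta$ be its generic point, $F$ its function field, and $K=\Gamma(Y,\str_Y)$. Pushforward along $Y\to X$ is exact and fully faithful on sheaves, and it preserves coproducts. We use it to regard sheaves on $Y$ as sheaves on $X$. The constant sheaf on $Y$ with value $F$ is $k(\eta)$.

Every point $x\in Y$ of codimension one is associated to $k(\eta)/\str_Y$. By Lemma~\ref{lem:devissage} we may choose a non-zero subsheaf $T_x\subseteq k(\eta)/\str_Y$ whose only associated point is $x$. The sum of the $T_x$ is direct, since their associated points are distinct.

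Let $I$ be the countable index set of Section~\ref{sec:systems}, and choose pairwise disjoint infinite sets $D_i$ of points of codimension one, for $i\in I$. Define sheaves
\[
\str_Y\subseteq L_i\subseteq k(\eta)\qquad\text{by}\qquad L_i/\str_Y=\bigoplus_{x\in D_i}T_x.
\]
To a system $V$ over $K$ with subspaces $(V_i)_{i\in I}$ we attach the sheaf
\[
E(V)=V\otimes_K\str_Y+\sum_{i\in I}V_i\otimes_KL_i\ \subseteq\ V\otimes_Kk(\eta).
\]
Its stalk at $\eta$ is $V\otimes_KF$, and a morphism into $E(V)$ is determined by its stalk at $\eta$. A vector $v\in V$ defines a morphism $v\colon\str_Y\to E(V)$, which extends to $L_i$ if $v\in V_i$.

\begin{lem}\label{lem:types}
Every morphism $L_i\to E(V)$ is multiplication by an element of $V_i\otimes_KF$.
\end{lem}
\begin{proof}
It is multiplication by some $m\in V\otimes_KF$. Let $\ell\colon V\to K$ be a linear form vanishing on $V_i$, and put $c=(\ell\otimes F)(m)\in F$. For $x\in D_i$ we have
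\[
E(V)_x=V\otimes_K\str_{Y,x}+V_i\otimes_KL_{i,x},
\]
and hence $cL_{i,x}\subseteq\str_{Y,x}$. As $L_{i,x}$ properly contains $\str_{Y,x}$, the function $c$ is not a unit at $x$. A non-zero rational function is a unit at all but finitely many points of codimension one, so $c=0$. This holds for all $\ell$, so $m\in V_i\otimes_KF$.
\end{proof}

\begin{prop}\label{prop:bricks}
Let $V$ and $V'$ be obtained, as in Section~\ref{sec:systems}, from distinct members of a family as in Theorem~\ref{thm:corner}. Then $\End(E(V))=K$ and $\Hom(E(V),E(V'))=0$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:types}, the stalk at $\eta$ of a morphism $E(V)\to E(V')$ sends $V_i$ into $V'_i\otimes_KF$. So the morphism is zero by Lemma~\ref{lem:systems}. In the same way, an endomorphism of $E(V)$ is multiplication by some $c\in F$.

Choose $v\in V$ outside all the $V_i$. Inside $V\otimes_K(k(\eta)/\str_Y)$ we have
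\[
E(V)/(V\otimes_K\str_Y)=\bigoplus_iV_i\otimes_K(L_i/\str_Y).
\]
Suppose a local section $v\otimes\tau$ lies in this subsheaf. Applying a linear form with value $1$ at $v$ gives $\tau=\sum_i\tau_i$ with $\tau_i$ a section of $L_i/\str_Y$. Comparing components gives $v\otimes\tau_i\in V_i\otimes_K(L_i/\str_Y)$, and so every $\tau_i$ is zero. Thus $E(V)$ meets $v\otimes k(\eta)$ in $v\otimes\str_Y$. Since $v\otimes c$ is a global section of $E(V)$, we conclude that $c\in\Gamma(Y,\str_Y)=K$.
\end{proof}

\subsection{A substitute for finite generation}

Fix one of the systems $V=U\oplus W$ of Section~\ref{sec:systems} and put $E=E(V)$. To control $\Loc(E)$ we need to understand maps from $E$ into transfinite extensions. Although $E$ is very large, it behaves for this purpose like a coherent sheaf. This is the reason for adding the summand $W=U^\NN$.

\begin{defn}
An \emph{$E$-chain} is an ascending chain $(G_\alpha)_{\alpha<\gamma}$ of sheaves on $X$, indexed by a limit ordinal, such that $G_\beta=\bigcup_{\alpha<\beta}G_\alpha$ for limit ordinals $\beta$ and each $G_{\alpha+1}/G_\alpha$ embeds into a coproduct of copies of $E$. There is no condition on $G_0$.
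\end{defn}

Call a sheaf $Q$ on $X$ \emph{torsion-free} if each of its non-zero subsheaves has a non-zero stalk at $\eta$. A morphism $C\to Q$ is then zero as soon as it vanishes on a subsheaf $C'$ with $C'_\eta=C_\eta$. When $C\subseteq k(\eta)$, any non-zero subsheaf $C'$ will do. Coproducts of copies of $E$ are torsion-free.

\begin{lem}\label{lem:rankone}
Let $G$ be the union of an $E$-chain $(G_\alpha)_{\alpha<\gamma}$ and let $\alpha<\gamma$. Then $G/G_\alpha$ is torsion-free. If $L\subseteq k(\eta)$ satisfies $\Hom(L,E)=0$, then $\Hom(L,G/G_\alpha)=0$.
\end{lem}
\begin{proof}
We may assume $\alpha=0$ and $G_0=0$. Let $C\subseteq G$ be non-zero. The least $\beta$ with $C\cap G_\beta\neq0$ is a successor, and $C\cap G_\beta$ embeds into the torsion-free sheaf $G_\beta/G_{\beta-1}$. So $C_\eta\neq0$. This proves the first claim, for every $\alpha$.

Now let $\psi\colon L\to G$ be non-zero. By the first claim, $\psi$ factors through $G_\beta$ as soon as $\psi^{-1}(G_\beta)\neq0$. So the least such $\beta$ is a successor, and $\psi$ induces a non-zero morphism $L\to G_\beta/G_{\beta-1}$. This gives a non-zero morphism $L\to E$.
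\end{proof}

\begin{prop}\label{prop:small}
Let $G$ be the union of an $E$-chain $(G_\alpha)_{\alpha<\gamma}$. Every morphism $\phi\colon E\to G$ factors through some $G_\alpha$.
\end{prop}
\begin{proof}
Let $V^\alpha$ be the subgroup of all $v\in V$ such that $\phi v\colon\str_Y\to G$ factors through $G_\alpha$, and put $V^\gamma=V$. As $G/G_\alpha$ is torsion-free, $v$ lies in $V^\alpha$ as soon as $(\phi v)^{-1}(G_\alpha)\neq0$. Hence
\begin{equation}\label{eq:continuous}
V^\beta=\bigcup_{\alpha<\beta}V^\alpha\qquad\text{for every limit ordinal }\beta\leq\gamma.
\end{equation}
For the same reason it suffices to find $\alpha<\gamma$ with $V^\alpha=V$.

Let $S\subseteq I$ satisfy $\bigcap_{i\in S}V_i=0$, and let $v_i\in V_i$ for $i\in S$ be pairwise congruent modulo $V^\alpha$, where $\alpha<\gamma$. We claim that they all lie in $V^\alpha$. The morphisms $L_i\to G/G_\alpha$ induced by the $\phi v_i$ agree on $\str_Y$. Since the sum of the $L_i/\str_Y$ is direct, they glue to a morphism from $L=\sum_{i\in S}L_i$ to $G/G_\alpha$. By Lemma~\ref{lem:types} a morphism $L\to E$ is multiplication by an element of $\bigcap_{i\in S}(V_i\otimes_KF)=0$. So the glued morphism is zero by Lemma~\ref{lem:rankone}, which proves the claim.

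We apply this to the two intersections in \eqref{eq:intersections}. For $w\in W$ we obtain
\begin{equation}\label{eq:closed}
w\in V^\alpha\quad\Longleftrightarrow\quad\pi_n(w)\in V^\alpha\text{ for all }n.
\end{equation}
From left to right use the vectors $\pi_n(w)\in U$ and $\pi_n(w)+w\in H_n$. From right to left use $w\in W$ together with all the $\pi_n(w)+w\in H_n$. Note that \eqref{eq:closed} holds trivially for $\alpha=\gamma$.

Suppose that no $V^\alpha$ with $\alpha<\gamma$ contains $U$. Then we can choose ordinals $\alpha_0<\alpha_1<\cdots$ below $\gamma$ and vectors $u_n\in U$ with $u_n\in V^{\alpha_{n+1}}\setminus V^{\alpha_n}$. Put $\beta=\sup_n\alpha_n$ and $w=(u_n)_n\in W$. By \eqref{eq:closed} we have $w\in V^\beta$. By \eqref{eq:continuous} we have $w\in V^{\alpha_n}$ for some $n$. Then \eqref{eq:closed} gives $u_n\in V^{\alpha_n}$, a contradiction. So $U\subseteq V^\alpha$ for some $\alpha<\gamma$, and $W\subseteq V^\alpha$ follows from \eqref{eq:closed}.
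\end{proof}

\subsection{Separating localizing subcategories}

We now pass from the vanishing of $\Hom$ to a statement about localizing subcategories. The method is to attach cells in positive degrees only, as is done for compact objects in \cite{KN}. Proposition~\ref{prop:small} allows us to continue this transfinitely. We need no information about higher extension groups.

\begin{prop}\label{prop:separate}
Let $E'$ be a non-zero sheaf on $X$ with $\Hom(E,E')=0$. Then $E'$ does not lie in $\Loc(E)$.
\end{prop}
\begin{proof}
First note that $\Hom(E,E^{(B)})=K^{(B)}$ for every set $B$. Indeed, the components of a morphism $E\to E^{(B)}$ are scalars, and almost all of them vanish on a given non-zero coherent subsheaf of $E$.

Choose a regular cardinal $\theta$ such that the functors $\Hom_{\sfD(X)}(\Sigma^nE,-)$ commute with colimits of $\theta$-indexed chains of complexes. This is possible because the derived $\infty$-category of a Grothendieck category is presentable \cite[Proposition~1.3.5.21]{Lurie}, and filtered colimits of complexes are homotopy colimits.

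We construct a chain of complexes $(N_\alpha)_{\alpha\leq\theta}$ with $N_0=E'$, taking colimits at limit ordinals. Writing $G_\alpha=H^0(N_\alpha)$, it will have the following properties:
\begin{enumerate}
\item $H^i(N_\alpha)=0$ for $i<0$;
\item $G_\alpha\to G_{\alpha+1}$ is injective, and its cokernel embeds into a coproduct of copies of $E$;
\item $\Hom(E,N_\alpha)=0$, or equivalently $\Hom(E,G_\alpha)=0$;
\item every morphism $\Sigma^{-n}E\to N_\alpha$ with $n\geq1$ becomes zero in $N_{\alpha+1}$.
\end{enumerate}

Suppose $N_\alpha$ is given. For $n\geq1$ let $B_n$ be a basis of $\Hom(\Sigma^{-n}E,N_\alpha)$ over $\End(E)=K$, and complete the evaluation map to a triangle
\[
C=\coprod_{n\geq1}\Sigma^{-n}E^{(B_n)}\lto N_\alpha\lto N_{\alpha+1}\lto\Sigma C.
\]
To realize $N_\alpha\to N_{\alpha+1}$ by a chain map, pass to a K-injective resolution of $N_\alpha$ and take a mapping cone. Property (4) is clear. The complex $C$ has cohomology in positive degrees only, and $H^1(C)=E^{(B_1)}$. This gives (1) and (2). In the exact sequence
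\[
0=\Hom(E,N_\alpha)\to\Hom(E,N_{\alpha+1})\to\Hom(E,\Sigma C)\to\Hom(E,\Sigma N_\alpha)
\]
the third term is $\Hom(E,E^{(B_1)})=K^{(B_1)}$. The last map is bijective by the choice of $B_1$, and (3) follows.

At a limit ordinal $\gamma$, cohomology commutes with the colimit. So (1) holds, and $G_\gamma$ is the union of the $E$-chain $(G_\alpha)_{\alpha<\gamma}$. Then (3) follows from Proposition~\ref{prop:small}.

Put $N=N_\theta$. The group $\Hom(\Sigma^nE,N)$ vanishes for $n>0$ by (1), for $n=0$ by (3), and for $n<0$ by (4) and the choice of $\theta$. So $N\in\Loc(E)^\perp$. The morphism $E'\to N$ is non-zero, since it is injective on $H^0$. Hence $E'\notin\Loc(E)$.
\end{proof}

\subsection{The dichotomy}

We drop the assumption on $X$ and put the two cases together.

\begin{thm}\label{thm:dichotomy}
For a noetherian scheme $X$ the following are equivalent:
\begin{enumerate}
\item every non-zero coherent sheaf on $X$ has a non-zero global section;
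\item the structure sheaf generates $\sfD(X)$;
\item the assignment $\mcV\mapsto\Gamma_\mcV\sfD(X)$ is a bijection from the subsets of $X$ to the localizing subcategories of $\sfD(X)$;
\item every localizing subcategory of $\sfD(X)$ is cohomological;
\item the localizing subcategories of $\sfD(X)$ form a set.
\end{enumerate}
If these conditions fail, then for every cardinal $\lambda$ there are $\lambda$ pairwise incomparable localizing subcategories, each generated by a single sheaf.
\end{thm}
\begin{proof}
That (1) implies (2) is Proposition~\ref{prop:generate}.

Assume (2) and let $\sfL$ be localizing. The objects $M$ with $M\otimes\sfL\subseteq\sfL$ form a localizing subcategory containing $\str_X$. So $\sfL$ is an ideal, and (3) follows from Theorem~\ref{thm:ideals}.

The subcategory $\Gamma_\mcV\sfD(X)$ is cohomological, as witnessed by the functor
\[
\sfD(X)\lto\QCoh X,\qquad M\longmapsto\coprod_{x\notin\mcV}H^0(k(x)\otimes M).
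\]
So (3) implies (4). By Lemma~\ref{lem:cohomset}, (4) implies (5).

Finally, suppose (1) fails and let $\lambda$ be a cardinal. Theorem~\ref{thm:corner} and Proposition~\ref{prop:bricks} provide $\lambda$ sheaves $E(V)$ with no non-zero morphisms between distinct ones. By Proposition~\ref{prop:separate} the subcategories $\Loc(E(V))$ are pairwise incomparable. As $\lambda$ is arbitrary, (5) fails.
\end{proof}

The conditions certainly fail when $X$ has an integral closed subscheme $Z$ of positive dimension such that $\Gamma(Z,\str_Z)$ is a field, since the ideal of a closed point of $Z$ then has no non-zero sections.

\begin{cor}
Let $X$ be either proper over a noetherian ring or an algebraic group over a field. The localizing subcategories of $\sfD(X)$ form a set if and only if $X$ is affine.
\end{cor}
\begin{proof}
Affine schemes have enough sections. A proper morphism which is not finite has a closed fibre of positive dimension, and a component of such a fibre provides $Z$ as above. An algebraic group which is not affine has a non-trivial closed anti-affine subgroup. This subgroup is smooth and connected, and its only global functions are the constants; see \cite{Brion}.
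\end{proof}

In particular the projective line falls on the second side of the dichotomy. We end with examples showing that the dividing line is neither quasi-affineness nor the absence of complete curves.

\begin{ex}
Suppose $X$ admits a morphism to an affine scheme $S$ whose fibres are quasi-affine. Then $X$ has enough sections. Indeed, by Lemma~\ref{lem:devissage} it suffices to consider a non-zero ideal on an integral closed subscheme $Z$, and we may replace $S$ by the reduced closure of the image of $Z$. The ideal has a non-zero section on the generic fibre of $Z\to S$, and hence on $Z$ by flat base change.

So Neeman's classification holds for the line with a doubled origin. It also holds for the surface obtained by blowing up the origin of $\AA^2$ and deleting one point of the exceptional curve. Neither scheme is quasi-affine. If the deleted point is put back, the localizing subcategories cease to form a set.
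\end{ex}

\begin{ex}
Let $X$ be the non-split extension of a complex elliptic curve by the additive group. This is Serre's example of a surface whose analytification is $\mathbb{C}^\times\times\mathbb{C}^\times$, so it contains no complete curve. It is an algebraic group which is not affine, and therefore the localizing subcategories of $\sfD(X)$ do not form a set.
\end{ex}

\begin{thebibliography}{99}

\bibitem{AJS}
L.~Alonso Tarr\'io, A.~Jerem\'ias L\'opez, and M.~J. Souto Salorio, \emph{Bousfield localization on formal schemes}, J. Algebra \textbf{278} (2004), 585--610.

\bibitem{Aoki}
K.~Aoki, \emph{The smashing spectrum of sheaves}, preprint (2024).

\bibitem{BS}
S.~Balchin and G.~Stevenson, \emph{Big categories, big spectra}, preprint (2021).

\bibitem{BF}
P.~Balmer and G.~Favi, \emph{Generalized tensor idempotents and the telescope conjecture}, Proc. Lond. Math. Soc. (3) \textbf{102} (2011), 1161--1185.

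\bibitem{BKS}
P.~Balmer, H.~Krause, and G.~Stevenson, \emph{The frame of smashing tensor-ideals}, Math. Proc. Cambridge Philos. Soc. \textbf{168} (2020), 323--343.

\bibitem{Brion}
M.~Brion, \emph{Anti-affine algebraic groups}, J. Algebra \textbf{321} (2009), 934--952.

\bibitem{Butler}
M.~C.~R. Butler, \emph{Torsion-free modules and diagrams of vector spaces}, Proc. London Math. Soc. (3) \textbf{18} (1968), 635--652.

\bibitem{Corner}
A.~L.~S. Corner, \emph{Fully rigid systems of modules}, Rend. Sem. Mat. Univ. Padova \textbf{82} (1989), 55--66.

\bibitem{GM}
R.~G\"obel and W.~May, \emph{Four submodules suffice for realizing algebras over commutative rings}, J. Pure Appl. Algebra \textbf{65} (1990), 29--43.

\bibitem{GMSVZ}
J.~O. G\'omez, M.~Medina-B\'arcenas, G.~Stevenson, B.~Villarreal, and \'A.~Zald\'ivar-Corichi, \emph{Geometric purity and the frame of smashing ideals}, arXiv:2601.20744 (2026).

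\bibitem{Keller}
B.~Keller, \emph{A remark on the generalized smashing conjecture}, Manuscripta Math. \textbf{84} (1994), 193--198.

\bibitem{KN}
B.~Keller and P.~Nicol\'as, \emph{Weight structures and simple dg modules for positive dg algebras}, Int. Math. Res. Not. IMRN (2013), 1028--1078.

\bibitem{KS}
H.~Krause and G.~Stevenson, \emph{The derived category of the projective line}, arXiv preprint (2017).

\bibitem{Lurie}
J.~Lurie, \emph{Higher algebra}, September 2017 version.

\bibitem{NeeChro}
A.~Neeman, \emph{The chromatic tower for $D(R)$}, with an appendix by M.~B\"okstedt, Topology \textbf{31} (1992), 519--532.

\bibitem{Ringel}
C.~M. Ringel, \emph{Tame algebras are wild}, Algebra Colloq. \textbf{6} (1999), 473--480.

\bibitem{Shelah}
S.~Shelah, \emph{Infinite abelian groups, Whitehead problem and some constructions}, Israel J. Math. \textbf{18} (1974), 243--256.

\end{thebibliography}

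\end{document}
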